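# Open ASEP on the half-line converges to the half-space KPZ fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that half-line ASEP with fixed asymmetry converges to the half-space KPZ fixed point. The result covers general initial data and arbitrary entry and exit rates, both in the critical window and in the maximal current phase. Convergence of the basic coupling to the half-space directed landscape follows. The proof uses a Littlewood-type boundary identity to construct a pair of queues that commutes with ASEP. This commutation reduces the problem to short times away from the boundary.

## 1. Results

Fix $q\in[0,1)$. Particles on $\{1,2,\dots\}$ jump right at rate $1$ and left at rate $q$, subject to exclusion. They enter site $1$ at rate $\alpha>0$ and leave it at rate $\gamma\ge0$. There are unique $A\ge0$ and $B\in(-1,0]$ with
$$\alpha=\frac{1-q}{(1+A)(1+B)},\qquad \gamma=-AB\alpha .$$
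The Bernoulli measure of density $1/(1+A)$ is stationary. The value $A=1$ is critical, and $A<1$ is the maximal current phase.

The height function satisfies $H(x)\equiv x \pmod 2$ and $H(x)-H(x-1)=2\eta(x)-1$, where $\eta$ is the occupation variable. An entry lowers $H(0)$ by $2$ and an exit raises it by $2$. We call
$$h_t(x)=N^{-1}H\big(2N^3t/(1-q),\,2N^2x\big)+N^2t \tag{1}$$
the *profile*, interpolating linearly in $x$. Write $\mathsf K^N_tf$ for the profile started from $f$. We let $A,B$ depend on $N$ and assume
$$N(1-A_N)\to u\in(-\infty,\infty],\qquad \inf_N B_N>-1. \tag{2}$$
This includes every fixed pair of rates with $A\le1$.

Let $\mathcal L^\rho$, $\rho\in[-\infty,\infty)$, be the half-space directed landscape of Dauvergne and Zhang [DZ]. The half-space KPZ fixed point is
$$\mathsf P^u_tf(y)=\sup_{x\ge0}\big(f(x)+\mathcal L^{-u/2}(x,0;y,t)\big).$$

Let $f:[0,\infty)\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$. We say that profiles $f_N$ converge to $f$ *in UC* if:

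- $f_N(x)\le C(1+x)$, with $C$ independent of $N$;
- $\limsup f_N(x_N)\le f(x)$ whenever $x_N\to x$;
- every $x$ has a sequence $x_N\to x$ with $f_N(x_N)\to f(x)$.

**Theorem 1.** Assume (2), and let $f_N\to f$ in UC. For every $t>0$, $\mathsf K^N_tf_N$ converges in law to $\mathsf P^u_tf$, uniformly on compact subsets of $[0,\infty)$.

The *narrow wedge* at $x$ is the smallest profile that vanishes at $x$. Using common Poisson clocks, let $\mathcal L_N(x,s;y,t)$ be the profile at $(y,t)$ started at time $s$ from this wedge.

**Corollary 2.** Under (2), $\mathcal L_N$ converges to $\mathcal L^{-u/2}$ in finite-dimensional distributions.

### Previous results

For $q>0$, Barraquand, Borodin, Corwin and Wheeler [BBCW] proved GOE fluctuations for one critical choice of rates. He [He] proved the GSE, GOE, crossover and Gaussian limits. Both results concern the height at the single point $x=0$, from the empty initial state.

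For TASEP ($q=\gamma=0$), the fixed point limit is due to Zhang [Zh] and the landscape limit to [DZ]. Polynuclear growth, another zero-temperature model, is treated in [PNG]. For ASEP on the whole line, see [QS, ACH].

The half-line problem for ASEP is raised in [DZ, Remark 1.5] and recorded as open in [Per]. To our knowledge, Theorem 1 is new for $q>0$ even for the empty initial state and one point $y>0$. In that case it gives the crossover laws known for last passage percolation [BBCS].

### Method

Chen and Ding [CD] prove a two-parameter skew Littlewood identity through a local relation between $2\times2$ matrices. In that relation a line of unbounded capacity, closed by weights with a product generating function, passes through a boundary matrix. We use this idea with the unbounded line as a queue and the matrix as the boundary generator of ASEP. Our weight (6) is the product of their two zero-spin generating functions and one coupling factor.

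This produces an operator that commutes with ASEP and whose scaling limit does not depend on $q$. For commuting operators,
$$K^n-S^n=\Big(\sum_{j<n}K^jS^{n-1-j}\Big)(K-S).$$
So it suffices to compare the two dynamics over one short time step, on an observable located away from the boundary. Whole-line results make this comparison possible.

Commuting double-row operators go back to Sklyanin [Sk]; for open ASEP see [LP]. Virág [Vi] used commutation with Brownian rows on the whole line. A different Lindeberg argument appears in [DZ].

## 2. Preliminaries

Under common Poisson clocks, ASEP has the following standard properties.

- It preserves the order of profiles and commutes with vertical shifts. Hence it does not increase uniform distance.
- If $g-f$ is nondecreasing, meaning that $g$ has more particles, this remains true.
- At fixed $B$, decreasing $A$ increases $\alpha$ and decreases $\gamma$. This lowers heights and adds particles.

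For an interval $I$, let $f^I$ be the smallest profile equal to $f$ on $I$. In continuum models $f^I=-\infty$ outside $I$. We round Lipschitz functions to lattice profiles without comment. Brownian motions have variance $2$ per unit length unless stated otherwise.

We use the following known results. Here $\mathcal L$ is the whole-line directed landscape, and $\mathsf F_tf(y)=\sup_{x\in\mathbb R}(f(x)+\mathcal L(x,0;y,t))$.

**(I1)** [ACH] Suppose $f_N\to f$ locally uniformly on $\mathbb R$, $f$ is continuous, and $f_N\le C(1+|x|)$. Then ASEP on $\mathbb Z$, scaled by (1), converges to $\mathsf F_tf$ in finite-dimensional distributions. Also, by [DOV], $|\mathcal L(x,0;0,1)+x^2|\le r(1+|x|)$ for all $x$, outside probability $Ce^{-cr}$.

**(I2)** [LS] Consider stationary ASEP on $\mathbb Z$ with density in $[1/4,3/4]$. Its height at time $T$ on the characteristic through the origin differs from its mean by more than $rT^{1/3}$ with probability at most $Ce^{-cr^{3/2}}$, for $1\le r\le cT^{2/3}$.

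**(I3)** [DZ, Theorems 1.3 and 1.6] The function $\mathcal L^\rho$ is continuous, and almost surely $\mathcal L^\rho(x,0;y,t)=-(x-y)^2/t+O(\log^2(2+x+y))$. The *reference TASEP* has $\alpha=1/2+u/(4N)$, or $\alpha=1$ if $u=\infty$. For it, $\mathcal L_N\Rightarrow\mathcal L^{-u/2}$ locally uniformly. TASEP obeys the variational formula exactly, so Theorem 1 holds for it when $f_N=f_N^{[0,\ell]}$ with $\ell$ fixed.

**(I4)** Take $m$ independent Brownian motions of drift $-2m^{1/3}$. Let $\Pi_m(x,y)$ be their last passage value from $x$ to $y+m^{1/3}/2$, minus $m^{2/3}$. Then $\Pi_m\Rightarrow\mathcal L(\cdot,0;\cdot,1)$ locally uniformly [DOV]. By [LR] and [DV, Proposition 4.3], for large $m$ and $1\le r\le m^{1/3}$, outside probability $Ce^{-cr}$,
$$\Pi_m(0,0)\ge-r,\qquad \Pi_m(x,0)\le Cr-c\min(x^2,m^{1/3}|x|)\quad\text{for all }x.$$

**(I5)** (Burke–Pitman; see [OY].) Let $h,W$ be independent two-sided Brownian motions of drifts $\theta$ and $-b<\theta$. Then $h'(y)=\sup_{z\le y}(h(z)+W(y)-W(z))$ has the same increment law as $h$. The gap $h'(0)-h(0)$ is exponential with rate $(b+\theta)/2$. If $\Sigma$ is a two-sided Brownian motion with negative drift and any variance, and $I(x)=\inf_{z\le x}\Sigma(z)$, then $2I-\Sigma$ has the same increment law as $\Sigma$.

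The next lemma uses the label process of Balázs and Seppäläinen [BS]; compare [QS, Appendix B].

**Lemma 3.** On the line or half-line, suppose $h^2_0-h^1_0$ is nondecreasing and $h^3_0=\max(h^1_0,h^2_0)$. Outside probability $C_tN^3e^{-c\sqrt N}$,
$$0\le h^3_s(x)-\max(h^1_s(x),h^2_s(x))\le N^{-1/2}\qquad\text{for all }x\text{ and }s\le t.$$

*Proof.* Work in lattice units and put $d=(H^2-H^1)/2$. Give label $k$ to the discrepancy at which $d$ steps from $k-1$ to $k$. At all times
$$(H^3-H^1)/2=F(d),$$
where initially $F(k)=k_+$, and $F(k)-F(k-1)$ is the $\eta^3$-occupation of discrepancy $k$. This persists when a discrepancy is destroyed at the boundary, because the height differences at $0$ then become those at $1$.

The function $F$ changes only when two discrepancies are adjacent. They then exchange occupations at the ASEP rates, using clocks that move neither $H^1$ nor $H^2$. Given $H^1,H^2$, the process $F$ is therefore an exclusion process whose bonds are switched on and off.

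Every bond is reversible for the probability measure proportional to $q^{\sum_k(F(k)-k_+)}$ on $\{F\ge k_+\}$. Since $F$ starts at the minimal state, it stays below a stationary copy $F^*$. Thus $0\le F(k)-k_+\le F^*(0)$. The variable $F^*(0)$ has exponential tails and jumps at rate at most $1$, which gives the bound. ∎

## 3. Queues that commute with ASEP

This section uses lattice units. Fix $0<\beta<1$ and define matrices indexed by $\{0,1\}$:
$$w_n=\begin{pmatrix}1&\beta\\1-q^n&\beta+q^n\end{pmatrix},\qquad \hat w=\begin{pmatrix}0&\beta\\0&\beta\end{pmatrix}.$$

A *right row* maps $H$ to a random $H'\ge H$, with gaps $n_x=(H'(x)-H(x))/2$. It starts from a given $n_0$. If $n_{x-1}=n$ and $\eta(x)=i$, it chooses $\eta'(x)=j$ with probability $w_n(i,j)/(1+\beta)$.

Equivalently, take a walk $S$ with $S(0)=0$ and up-step probability $\beta/(1+\beta)$, and independent variables with $\mathbb P(\Gamma_x\ge n)=q^n$. The path $H'$ copies the steps of $S$, except that a down-step becomes an up-step when $\eta(x)=1$ and $n_{x-1}\le\Gamma_x$. So $H'-S$ is nondecreasing, and
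$$\max\Big\{H'(0),\max_{1\le z\le y}(H-S)(z)\Big\}\le (H'-S)(y)\le\max\Big\{H'(0),\max_{1\le z\le y}(H-S+2\Gamma)(z)\Big\}. \tag{3}$$
In this construction, changing $n_0$ by $r$ changes $H'$ by at most $2r$ everywhere.

A *left row* is the mirror image. It runs from right to left with weights $v_n(i,j)=w_n(1-i,1-j)$, where $n=n_x$. Put $\hat v(i,j)=\hat w(1-i,1-j)$. We apply it to configurations with finitely many particles, starting with gap $0$ beyond the last particle.

Let $\mathsf R$ be the right row with $n_0=0$. For $A\beta<1$, let $\mathsf T$ be a left row followed by a right row whose initial gap is independent, with law
$$\mathbb P(n_0=n)=(A\beta;q)_\infty (A\beta)^n/(q;q)_n .$$
Write $\mathsf K^A$ for ASEP with parameters $(A,B)$, run for any fixed time. Products of these random maps are compositions, with independent randomness.

**Proposition 4.** Suppose $|B|,|AB|\le1-c$. Let $H$ have finitely many particles. Let $\varphi$ be bounded, depend on finitely many heights, and be $1$-Lipschitz in the uniform norm. Then
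$$\text{(a)}\quad|\mathbb E\varphi(\mathsf T\mathsf K^AH)-\mathbb E\varphi(\mathsf K^A\mathsf TH)|\le C,\qquad \text{(b)}\quad|\mathbb E\varphi(\mathsf R\mathsf K^\beta H)-\mathbb E\varphi(\mathsf K^0\mathsf RH)|\le C,$$
where $C$ depends only on $q$ and $c$.

*Proof.* We first prove exact identities in which the initial gap has a signed distribution.

**Step 1: the bulk.** Regard the weights as matrices in the incoming and outgoing gap. Put $U(n,n+1)=1$, $D(n,n-1)=1-q^n$ and $Q(n,n)=q^n$, with all other entries zero. Then
$$UD=1-qQ,\quad DU=1-Q,\quad UQ=qQU,\quad QD=qDQ. \tag{4}$$
The entries $00,01,10,11$ of $w$ are $1,\beta U,D,\beta+Q$. Those of $\hat w$ are $0,\beta U,0,\beta$. For two consecutive sites, the matrices $X=w\otimes w$ and $\hat X=\hat w\otimes w-w\otimes\hat w$ are
$$X=\begin{pmatrix}1&\beta U&\beta U&\beta^2U^2\\ D&\beta+Q&\beta UD&\beta U(\beta+Q)\\ D&\beta DU&\beta+Q&\beta(\beta+Q)U\\ D^2&D(\beta+Q)&(\beta+Q)D&(\beta+Q)^2\end{pmatrix},\quad
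\hat X=\beta\begin{pmatrix}0&-U&U&0\\0&-1&UD&UQ\\0&-DU&1&-QU\\0&-D&D&0\end{pmatrix}.$$
Let $\mathsf g$ be the bond generator, with $10\to01$ at rate $1$ and $01\to10$ at rate $q$. By (4), entry by entry,
$$\mathsf gX-X\mathsf g=(1-q)\hat X. \tag{5}$$

Sum (5) over the bonds in $[1,M]$. For the right row we get $1-q$ times the row with a hat at site $1$, minus the same with a hat at site $M$. For the left row the signs are reversed.

Take $M$ well beyond the particles of $H$ and the sites on which $\varphi$ depends. In the right row, summing over the last output shows that the hat at $M$ contributes the factor $\beta/(1+\beta)$. In the left row the input and gap at $M$ are zero, which gives the same factor. In a double row these two terms cancel.

**Step 2: the boundary, for (a).** Given that the left row ends with gap $m$, give initial gap $m'$ of the right row the weight $J(m,m')$ defined by
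$$G(z,\zeta)=\sum_{m,m'\ge0}\frac{z^m\zeta^{m'}}{(q;q)_m}J(m,m')=\frac{(A\beta,B\beta,ABz\zeta;q)_\infty}{(z,ABz,A\beta\zeta,B\beta\zeta;q)_\infty}. \tag{6}$$
Call the resulting signed kernel $\tilde{\mathsf T}$.

Now fix the two gaps $m,m'$ at $x=1$. Boundary moves do not change them. If site $1$ has input $i$ and final output $k$, its weight together with the boundary is
$$V_{ik}=\sum_j v_m(i,j)\,J(m+i-j,\,m'+j-k)\,w_{m'+j-k}(j,k).$$
Define $\hat V$ in the same way, with $v\hat w-\hat vw$ in place of $vw$. By Step 1, $\tilde{\mathsf T}$ commutes with the generator if
$$\mathsf bV-V\mathsf b+(1-q)\hat V=0,\qquad \mathsf b=\begin{pmatrix}-\alpha&\alpha\\ \gamma&-\gamma\end{pmatrix}.$$
With $e=AB$ and $\kappa=(1+A)(1+B)$, this says
$$\begin{gathered}V_{10}+eV_{01}=-\kappa\hat V_{00}=\kappa\hat V_{11},\\ V_{00}-V_{11}+(1+e)V_{01}=\kappa\hat V_{01},\qquad e(V_{00}-V_{11})-(1+e)V_{10}=\kappa\hat V_{10}.\end{gathered}\tag{7}$$

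Take generating functions as in (6) and divide by $G$. Put $\Delta=1-ez\zeta$ and
$$\rho_1=\frac{G(qz,\zeta)}{G}=\frac{(1-z)(1-ez)}\Delta,\qquad \rho_2=\frac{G(z,q\zeta)}{G}=\frac{(1-A\beta\zeta)(1-B\beta\zeta)}\Delta.$$
The two matrices become
$$V=\begin{pmatrix}\beta+\rho_1+z\frac{1-\rho_2}\zeta&\beta\zeta(\beta+\rho_1)+z(\beta+\rho_2)\\[2pt] \beta\frac{1-\rho_1}z+\frac{1-\rho_2}\zeta&\beta^2\zeta\frac{1-\rho_1}z+\beta+\rho_2\end{pmatrix},\qquad \hat V=\beta\begin{pmatrix}-1&\zeta\rho_1+z\\-\frac{1-\rho_1}z&1\end{pmatrix}.$$
Writing $\omega=(1+\beta)(z+\beta\zeta)$, we obtain
$$\Delta V_{10}=\beta\kappa-e\omega,\quad \Delta V_{01}=\omega-\beta\kappa z\zeta,\quad \Delta(V_{00}-V_{11})=\beta\kappa(z+\zeta)-(1+e)\omega,$$
$$\Delta\hat V_{01}=\beta\big(z+\zeta-(1+e)z\zeta\big),\qquad \Delta\hat V_{10}=-\beta\big(1+e-e(z+\zeta)\big).$$
These expressions satisfy (7).

**Step 3: the boundary, for (b).** Let $\tilde{\mathsf R}$ give initial gap $n$ the weight $\vartheta_n=(B\beta;q)_\infty(B\beta)^n/(q;q)_n$, with $\vartheta_{-1}=0$. For gap $m$ at $x=1$,
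$$V=\begin{pmatrix}\vartheta_m&\beta\vartheta_{m-1}\\B\beta\vartheta_m&(\beta+q^m)\vartheta_m\end{pmatrix},\qquad \hat V=\begin{pmatrix}0&\beta\vartheta_{m-1}\\0&\beta\vartheta_m\end{pmatrix}.$$
Now the term at $M$ remains. After division by the entry rate for $A=\beta$, the required identity is
$$\begin{pmatrix}-1&1\\-\beta B&\beta B\end{pmatrix}V-(1+\beta)V\begin{pmatrix}-1&1\\0&0\end{pmatrix}+(1+\beta)(1+B)\hat V=\beta(1+B)V.$$
Each entry follows from $B\beta\vartheta_{m-1}=(1-q^m)\vartheta_m$.

**Step 4: semigroups and signs.** By the $q$-binomial theorem, $J(m,\cdot)$ is the gap law of $\mathsf T$ convolved with a signed measure $\mu_m$. Its generating function is
$$\frac{(B\beta;q)_\infty}{(B\beta\zeta;q)_\infty}\sum_{r=0}^m\binom mr_q(AB)^r(\zeta;q)_r .$$
This equals $1$ at $\zeta=1$. It is bounded, uniformly in $m$, on a disc of radius greater than $1$. Hence $\mu_m$ has mass one and $\sum_r(1+r)|\mu_m(r)|\le C$. The same holds for $\vartheta$. In particular $\tilde{\mathsf T}$ and $\tilde{\mathsf R}$ are bounded operators.

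Compactly supported local functions form a core for the ASEP generator [Li]; the boundary moves are a bounded perturbation. So the generator identity extends to the whole domain. Write $e^{s\mathcal G}$ for the semigroup. Then $(\tilde{\mathsf T}e^{(t-s)\mathcal G}\varphi)(H_s)$ is a bounded martingale along ASEP started from a finite configuration. This gives exact commutation, which extends to bounded $\varphi$ by dominated convergence. The same argument applies to $\tilde{\mathsf R}$.

Finally, $\varphi$ and $e^{t\mathcal G}\varphi$ are both $1$-Lipschitz, and adding $r$ to the initial gap moves the output by at most $2r$. Replacing the signed kernels by $\mathsf T$ and $\mathsf R$ therefore changes each side by at most $C$. ∎

## 4. The Brownian limit of the queues

Take $\beta=1-b/N$ with $b>\max(0,-u)$, and write $\mathsf T^N,\mathsf R^N$ for the rescaled maps. The errors in Proposition 4 become $O(1/N)$.

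Let $W,W'$ be independent Brownian motions of drift $-b$. Let $\xi$ be an independent exponential variable of rate $(b+u)/2$, with $\xi=0$ if $u=\infty$. Define
$$\Psi(x,y)=W(x)+W'(y)+\max\Big\{\xi,\,-\min_{0\le z\le x\wedge y}(W+W')(z)\Big\},\qquad \mathsf T_bf(y)=\sup_{x\ge0}\big(f(x)+\Psi(x,y)\big).$$
Define $\Psi_N$ by the same formula from the two rescaled free walks and the rescaled initial gap. These three objects converge in law to $W,W',\xi$. Applying (3) to both rows gives
$$\sup_x\big(f(x)+\Psi_N(x,y)\big)\le\mathsf T^Nf(y)\le\sup_x\big(f(x)+\Psi_N(x,y)+\epsilon_N(1+x+y)\big). \tag{8}$$
Here $\epsilon_N\to0$ in probability, because the $\Gamma_x$ have geometric tails.

Suppose finite configurations $f_N$ converge locally uniformly to $f$, and $f_N\le C+cx$ with $c<b$. The drift of $W$ localizes the suprema in (8). Donsker's theorem then gives
$$\mathsf T^Nf_N\Rightarrow\mathsf T_bf\ \text{ locally uniformly},\qquad \sup_y\frac{\mathsf T^Nf_N(y)}{1+y}\ \text{ is tight}. \tag{9}$$
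The limit depends on neither $q$ nor $B$.

For finite $u$ and $b>|u|$, the *Brownian chain* on the half-line applies independent copies of $\mathsf T_b-4/b$ at times $16k/b^3$, $k\ge1$. On the whole line it applies $\mathsf R_b\mathsf L_b-4/b$ instead, where
$$\mathsf L_bf(z)=\sup_{x\ge z}\big(f(x)+W(x)-W(z)\big),\qquad \mathsf R_bf(y)=\sup_{z\le y}\big(f(z)+W'(y)-W'(z)\big).$$
By (I5), the whole-line chain preserves Brownian increments of any drift in $(-b,b)$. The half-line chain preserves those of drift $u$. Both chains preserve maxima exactly.

**Lemma 5.** (a) The random maps $\mathsf R_b\mathsf L_b$ and $\mathsf L_b\mathsf R_b$ have the same law.

(b) Let $f$ be continuous with $|f|\le C(1+|x|)$. As $b\to\infty$ with $m=tb^3/16$ an integer, the whole-line chain at time $t$ converges to $\mathsf F_tf$ in finite-dimensional distributions.

*Proof.* (a) Put $I(x)=\inf_{z\le x}(W+W')(z)$. The kernel of $\mathsf R_b\mathsf L_b$ is $W(x)+W'(y)-I(x\wedge y)$. Set $\tilde W=I-W$ and $\tilde W'=I-W'$. By (I5) and the independence of $W+W'$ and $W-W'$, this pair has the same increment law as $(W,W')$. Moreover $\sup_{z\ge x}(\tilde W+\tilde W')(z)=I(x)$. The kernel of $\mathsf L_b\mathsf R_b$ built from this pair is therefore
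$$I(x\vee y)-\tilde W(x)-\tilde W'(y)=W(x)+W'(y)-I(x\wedge y).$$

(b) By (a), the profile has the law of $\mathsf R_b^m\mathsf L_b^mf-4m/b$. After opposite translations by $2m/b^2$, each of the two blocks has a scaled copy of $\Pi_m$ as its kernel, corresponding to time $t/2$.

The bounds in (I4) and the monotonicity of maximizers localize the first supremum. So the first block converges locally uniformly to $\mathsf F_{t/2}f$. Its output has a tight linear upper bound, since $f$ lies below the maximum of two vertically shifted stationary profiles. The same reasoning applies to the second block, and metric composition finishes the proof. ∎

## 5. The boundary is not felt in a short time

This section treats ASEP and the Brownian chain together. For the chain, put $N=b$. In both models the rescaling $\sigma^{-1}h_{\sigma^3s}(\sigma^2x)$ replaces $N$ by $\sigma N$ and multiplies slopes by $\sigma$. We need two elementary facts.

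**Comparison.** Let a half-line solution $h$ and a whole-line solution $g$ use the same noise on $x>0$. If they are ordered on $[0,\infty)$ initially, they stay ordered there as long as they stay ordered at $x=0$. For ASEP this holds update by update. For the chain, the left row does not use the boundary, and the right row is monotone in its input and in its value at $0$.

**Very short times.** During a time interval of length at most $N^{-8/3}$,
$$\text{the height at }0\text{ moves by at most }N^{-0.55},\text{ outside probability }Ce^{-cN^{1/10}}. \tag{10}$$
For ASEP, the number of clock rings is Poisson with mean $O(N^{1/3})$, and each moves the height by at most $2/N$. For the chain we use (10) only in stationarity, with slope at most $N/2$ in absolute value. There are then at most $N^{1/3}$ steps. Each adds two exponential gaps of rate at least $N/4$ and subtracts $4/N$.

**Lemma 6.** On the whole line, let $r_0\le r\le N^{1/100}$, where $r_0$ is a large constant. If $|h_0(x)|\le r(1+|x|)$ for all $x$, then
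$$\mathbb P\Big(\sup_{s\le1}|h_s(0)|>r^5\Big)\le Ce^{-cr}.$$

*Proof.* Let $g^\theta$ be the stationary solution of slope $\theta$ with $g^\theta_0(0)=0$. For ASEP its density is $1/2+\theta/(4N)$. Couple these solutions so that their increments increase with $\theta$. For $|\theta|,a\le N^{1/20}$, $a\ge1$ and $N^{-8/3}/2\le s\le1$,
$$\mathbb P\big(|g_s^\theta(0)|>C(a^2+\theta^2)s^{1/3}\big)\le Ce^{-ca}. \tag{11}$$
For ASEP, apply (I2) at the characteristic point $-\theta s/2$ and add the random walk increment from there to $0$. For the chain, use Lemma 5(a) and apply the bounds in (I4) to each block, whose input is stationary.

Apply (11) to every dyadic time interval of length $2^{-k}$, with $a=r+k^2$. Use (10) on the finest scale. This gives
$$\sup_{s\le1}|g_s^\theta(0)|\le r^3\qquad(\theta=0,\pm2r).$$
This and the remaining statements hold outside probability $Ce^{-cr}$.

We have $h_0\le\max(g_0^{2r},g_0^{-2r})+2r$. Lemma 3 therefore gives $h_s(0)\le r^3+2r+1$.

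For the lower bound, put $\ell=r^3$ and $g=g_0^0$, and write
$$g=\max\big(g^{(-\infty,-\ell]},\,g^{[-\ell,\ell]},\,g^{[\ell,\infty)}\big).$$
The outer pieces lie below $g_0^{-2r}-r\ell$ and $g_0^{2r}-r\ell$ respectively. Their evolutions at $0$ are thus at most $r^3-r^4$. By Lemma 3, the evolution of the middle piece at $0$ is at least $-r^3-2$. Since $h_0\ge g^{[-\ell,\ell]}-3r^4$, we get $h_s(0)\ge-r^5$. ∎

**Lemma 7.** Fix $v$. On the half-line, let $h$ be either the stationary Brownian chain with $|u|\le v$, or an ASEP whose configuration lies at each time between Bernoulli configurations of slopes $\pm v$. Then
$$\limsup_{N\to\infty}\mathbb P\Big(\sup_{s\le1}|h_s(0)-h_0(0)|>M\Big)\le C_ve^{-cM^{1/5}}.$$

*Proof.* Assume that $h_0(0)=0$ and $M$ is large. For a time interval $I$ starting at $s_0$, put $O(I)=\sup_{s\in I}|h_s(0)-h_{s_0}(0)|$. Divide $[0,1]$ into eight equal intervals $I_j$, and put $\lambda=v+1$. At all their endpoints, outside probability $Ce^{-cM}$,
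$$|h_s(x)-h_s(0)|\le M+\lambda x\qquad(x\ge0). \tag{12}$$

Set $y=M/\lambda$. Start whole-line solutions $g^\pm$ from $\pm(2M+20\lambda|x-y|)$. By (12) they initially enclose $h$. Apply Lemma 6 at $0$ and at $y$. Outside probability $C\exp(-c\min(M^{1/5},N^{1/100}))$,
$$\pm g^\pm_s(0)\ge21M,\qquad |g_s^\pm(y)|\le3M\qquad(s\le1).$$

Suppose also that $O(I_j)\le10M$ for all $j$. If $|h(0)|\le5M$ at the start of $I_j$, then $|h(0)|\le15M$ throughout $I_j$. Comparison keeps $h$ between $g^-$ and $g^+$. At the end of $I_j$ we then have $|h(y)|\le3M$, and (12) gives $|h(0)|\le5M$ again. By induction $O([0,1])\le15M$.

Apply this argument after rescaling to an interval $I$ of length $8^{-k}$, with $M_k=(4/3)^kM$ in place of $M$. Put $a_k=15M(2/3)^k$. Summing over the eight subintervals of $I$,
$$\mathbb P(O(I)>a_k)\le\sum_{j=1}^8\mathbb P(O(I_j)>a_{k+1})+C\exp\big(-c\min(M_k^{1/5},(2^{-k}N)^{1/100})\big).$$
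Iterate until $8^{-k}\le N^{-8/3}$. Throughout, $2^{-k}N\ge N^{1/9}/2$. At the last level $a_k\ge N^{-0.52}$, so (10) applies. The total is at most $C\sum_k8^ke^{-cM_k^{1/5}}+o(1)$. ∎

Now fix $y_1,\dots,y_k>0$. Let $\varphi$ be a Lipschitz function of the heights at these points, decreasing in each and with values in $[0,1]$. Put $\chi(x)=(1-2|x|/\min_iy_i)_+$. For a half-line profile $f$, define $f^\pm(x)=f(|x|)\pm3\chi(x)$ on $\mathbb R$.

**Proposition 8.** Let $u$ be finite, and let $h$ be the stationary half-line process of either model, with $h_0(0)=0$. For small $\delta$,
$$\limsup_{N\to\infty}\mathbb E\sup_{a\in\mathbb R}\Big|\mathbb E[\varphi(h_\delta+a)\mid h_0]-\mathbb E[\varphi(\mathsf F_\delta h_0^++a)\mid h_0]\Big|\le Ce^{-\delta^{-c}}.$$
For the chain, the limit is taken with $\delta b^3/16$ an integer.

*Proof.* Start whole-line solutions $g^\pm$ from $h_0^\pm$. Rescale by $\sigma=\delta^{1/3}$, and apply Lemma 7 with $M=\sigma^{-1}$ and Lemma 6 with $r=\sigma^{-1/5}$. Outside probability $Ce^{-\delta^{-c}}+o(1)$, all three heights at $0$ move by at most $1$ before time $\delta$. Comparison then gives $g^-_\delta\le h_\delta\le g_\delta^+$ on $[0,\infty)$.

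Couple the initial profiles so that they converge almost surely, with a common linear bound. By (I1) or Lemma 5(b), the conditional laws of $g^\pm_\delta$ at the points $y_i$ approach those of $\mathsf F_\delta h_0^\pm$. The resulting convergence of expectations is uniform in $a$, because $\varphi$ is bounded and Lipschitz.

By the bound in (I1) and Brownian tail bounds, all maximizers defining $\mathsf F_\delta h_0^\pm(y_i)$ lie within $Cr\sigma^2$ of $y_i$, outside probability $Ce^{-cr}$. There $\chi=0$, so the two values coincide. Monotonicity of $\varphi$ finishes the proof. ∎

## 6. The critical window

Here we prove Theorem 1 when $u$ is finite, $f$ is continuous, and $f_N\to f$ locally uniformly with $f_N\le C(1+x)$. Fix $t$ and a window $[0,y_0]$.

**Step 1: upper bounds.** Start ASEP from a Bernoulli profile $g^\theta$ of slope $\theta$. Its configuration stays between those of two stationary processes, with suitable values of $A$, whose slopes tend to $\min(\theta,u)$ and $\max(\theta,u)$. By Lemma 7 and rescaling, $\mathsf K^N_tg^\theta(0)$ is tight.

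Suppose $f_N\le C+c_0x$. Comparing with $g^\theta$ for $\theta$ slightly above $c_0$ gives, for every $c_1>\max(c_0,u)$,
$$\mathsf K_t^Nf_N(x)\le C_N+c_1x\quad\text{with }C_N\text{ tight}. \tag{13}$$
Also $f_N^{[\ell,\infty)}\le g^{c_0+2}-\ell$ with probability tending to one as $\ell\to\infty$. Hence, uniformly over such $f_N$,
$$\sup_{[0,y_0]}\mathsf K^N_tf_N^{[\ell,\infty)}\to-\infty\quad\text{in probability, as }N\to\infty\text{ and then }\ell\to\infty. \tag{14}$$
By monotonicity in $A$, both statements also hold when $u=\infty$, with $c_1>\max(c_0,0)$. Together with (I3), (14) proves convergence of the reference TASEP for all continuous data.

**Step 2: subsequential limits.** Let $g$ be the stationary initial profile. Its evolution is tight in the locally uniform topology. By (14) and Lemma 3, for large $\ell_0$ the evolution of $g^{[0,\ell_0]}$ is bounded below on $[0,y_0]$ with probability close to one. By monotonicity, the same is true of any profile within distance $1$ of $f$ on $[0,\ell_0]$.

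Using (14) and Lemma 3 again, we may replace such a profile $f'\le C(1+x)$ by $f'^{[0,\ell]}$ for large $\ell$. Since ASEP does not increase uniform distance, we obtain:

> **(L)** Given $f,C,y_0$ and $0<\epsilon<1$, there is $\ell$ such that the following holds for large $N$. If $f',f''\le C(1+x)$ are within $\epsilon$ of $f$ on $[0,\ell]$, then $|\mathsf K_t^Nf'-\mathsf K^N_tf''|\le3\epsilon$ on $[0,y_0]$ with probability at least $1-\epsilon$.

For large $C$, the profile $g+f(0)$ satisfies these conditions with probability bounded away from zero. Its evolution remains tight after conditioning on this event, a device also used in [ACH]. Thus $\mathsf K^N_tf_N$ is tight.

Diagonalize over a countable set of functions that is dense in each set $\{f\le C(1+x)\}$, $C\in\mathbb N$, and use (L). Every sequence of scales then has a subsequence along which
$$\mathsf K^N_sf_N\Rightarrow\mathsf K_sf$$
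for all positive rational multiples $s$ of $t$ and all $f_N\to f$ as above. The law of $\mathsf K_sf$ is continuous on each set $\{f\le C(1+x)\}$.

The limit commutes with vertical shifts and preserves Brownian increments of drift $u$. By (13) and Skorokhod representation, it inherits the semigroup property. In the same way, Proposition 4(a), (9) and (13) give
$$\mathsf T_b\mathsf K_sf\overset d=\mathsf K_s\mathsf T_bf\qquad\text{if }b>|u|\text{ and }\limsup_{x\to\infty}f(x)/x<b. \tag{15}$$

**Step 3: identification.** Put $\delta=t/n$, and let $b\to\infty$ with $m=\delta b^3/16$ an integer. Define Markov operators
$$K\psi(f)=\mathbb E\psi(\mathsf K_\delta f),\qquad S\psi(f)=\mathbb E\psi(\mathsf T_b^mf-4m/b).$$
Let $h_0$ be a Brownian motion of drift $u$, and put
$$\|\psi\|=\mathbb E\sup_{a\in\mathbb R}|\psi(h_0+a)|.$$
Both operators preserve the increment law of $h_0$, so both are contractions for this seminorm. They commute by (15).

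Take $\varphi$ as in Proposition 8. That proposition compares $K\varphi$ and $S\varphi$ with the same whole-line quantity. Therefore
$$\limsup_{b\to\infty}\|K^n\varphi-S^n\varphi\|\le n\limsup_{b\to\infty}\|(K-S)\varphi\|\le Cne^{-(n/t)^c}.$$

The same bound holds for the limit $\mathsf P^u$ of the reference TASEP, with the same operator $S$. Letting $n\to\infty$ gives
$$\mathbb E\varphi(\mathsf K_tf)=\mathbb E\varphi(\mathsf P^u_tf)$$
for all vertical shifts $f$ of almost every Brownian path. By the continuity and positive probability statements of Step 2, this holds for every continuous $f$ with a linear upper bound. The functions $\varphi$ determine the law of a continuous profile. So every subsequential limit equals $\mathsf P_t^uf$. ∎

## 7. Completion of the proofs

We drop $t$ from the notation. In this section $\varphi$ is a bounded, Lipschitz, increasing function of finitely many heights.

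### The case $u=\infty$ with Lipschitz data

Let $f$ be Lipschitz and put $f_\epsilon=f-\epsilon(1+x)$. Let $\mathsf K^{N,b}$ and $\mathsf K^{N,\infty}$ have $A=1-b/N$ and $A=0$ respectively, with the same $B_N$. For large $N$,
$$\mathsf K^{N,\infty}f\le\mathsf K^Nf\le\mathsf K^{N,b}f.$$

Approximate $f_\epsilon$ from below by finite configurations. By (3), $\mathsf R^Nf_\epsilon\le f$ everywhere, with probability tending to one as $N\to\infty$ and then $b\to\infty$. A row never lowers a profile. Proposition 4(b) and Section 6 therefore give
$$\mathbb E\varphi(\mathsf P^bf_\epsilon)-o_b(1)\le\liminf_N\mathbb E\varphi(\mathsf K^Nf)\le\limsup_N\mathbb E\varphi(\mathsf K^Nf)\le\mathbb E\varphi(\mathsf P^bf). \tag{16}$$

First apply (16) to the reference TASEP, with data $f$ and $f+\epsilon(1+x)$. Letting $\epsilon\to0$ shows that $\mathbb E\varphi(\mathsf P^bf)\to\mathbb E\varphi(\mathsf P^\infty f)$ as $b\to\infty$. For general $q$, (16) now gives finite-dimensional convergence to $\mathsf P^\infty f$.

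The difference $\mathsf K^{N,b}f-\mathsf K^Nf$ is nonnegative and nonincreasing in $x$. At $x=0$ it tends to zero in probability as $N\to\infty$ and then $b\to\infty$, since the two terms have the same limit law. Hence the convergence is locally uniform.

### Finitely many narrow wedges

Now let $u\in(-\infty,\infty]$. Let $f_N$ be the smallest profile through finitely many points $(x_i^N,a_i^N)\to(x_i,a_i)$, let $f$ be its UC limit, and put $h_N=\mathsf K^Nf_N$. We first show that for every $\epsilon>0$,
$$\lim_{d\to0}\limsup_N\mathbb P\Big(\sup_{0\le y\le y'\le\min(y+d,y_0)}\big(h_N(y')-h_N(y)\big)>\epsilon\Big)=0. \tag{17}$$

Take $\ell>\max x_i$ and $g(x)=vx$. On $[0,y_0]$, the evolution of $g^{[0,\ell]}$ is at most $v\ell$ plus a tight variable that does not depend on $v$. On the other hand,
$$\mathsf P^ug\ge v(\ell+1)+\mathcal L^{-u/2}(\ell+1,0;\cdot,t).$$
For large $v$, Lemma 3 thus gives $\mathsf K^Ng^{[\ell,\infty)}=\mathsf K^Ng+o(1)$ on $[0,y_0]$, with probability close to one. The profile $g^{[\ell,\infty)}$ has more particles than $f_N$. So the increments of $h_N$ are bounded above by those of the tight sequence $\mathsf K^Ng$, up to $o(1)$. This proves (17).

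Put $g_\Lambda(x)=\Lambda^{-1}+\max_i(a_i-\Lambda|x-x_i|)$. Then $f_N\le g_\Lambda$ for large $N$, and $\mathsf P^ug_\Lambda\downarrow\mathsf P^uf$ by (I3). For fixed $b$ and large $\Lambda$, (8) gives $\mathsf T^Nf_N\ge g_\Lambda-\epsilon$ everywhere, with probability close to one. By Proposition 4(a) and the Lipschitz case,
$$\liminf_N\mathbb E\varphi\big(\mathsf T^Nh_N(y+d)\big)\ge\mathbb E\varphi\big(\mathsf P^uf(y+d)\big). \tag{18}$$

For large $b$ and then large $N$, with probability close to one, the upper kernel in (8) at $(x,y+d)$ is at most $\epsilon-\frac b2|x-y-d|$ for all $x$. By (13), for any fixed $M$ it follows that, again with probability close to one,
$$\mathsf T^Nh_N(y+d)\le\max\Big\{\sup_{[y,y+2d]}h_N+\epsilon,\,-M\Big\}.$$
Combine this with (17) and (18), and let $d\to0$, $\epsilon\to0$ and $M\to\infty$. We obtain
$$\liminf_N\mathbb E\varphi(h_N(y))\ge\mathbb E\varphi(\mathsf P^uf(y)).$$

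Take $\varphi=\arctan$. It follows that the nonnegative difference $\mathsf K^Ng_\Lambda(y)-h_N(y)$ tends to zero in probability, as $N\to\infty$ and then $\Lambda\to\infty$. This proves finite-dimensional convergence. By (17), the values of $h_N$ between nearby grid points are controlled by its values at those points. Since the limit is continuous, the convergence is locally uniform.

### General data

Let $f_N\to f$ in UC. Bound $f_N$ below by finitely many wedges, whose tips converge to the first $k$ points of a countable dense subset of the finite graph of $f$. For large $N$, bound it above by the Lipschitz function
$$\Lambda^{-1}+\max\Big\{\sup_z\big(f(z)-\Lambda|x-z|\big),\ (C+1)x-\Lambda\Big\},\qquad\Lambda>C.$$
The theorem holds for both bounds. By (I3) and Dini's theorem, both limits tend locally uniformly to $\mathsf P^uf$ as $k,\Lambda\to\infty$. Ordered random functions with the same law are equal, so the two bounds squeeze $\mathsf K^Nf_N$. This proves Theorem 1. ∎

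### Proof of Corollary 2

We use the characterization theorem of [DZ]. A continuous process $\mathcal M(x,s;y,t)$ has the law of $\mathcal L^{-u/2}$ if:

1. it satisfies the reverse triangle inequality;
2. its increments over disjoint time intervals are independent;
3. it has fixed point marginals, meaning that $\sup_x(f(x)+\mathcal M(x,s;\cdot,t))$ has the law of $\mathsf P^u_{t-s}f$.

Fix a countable dense set of coordinates containing the points of interest. Let $\mathcal M$ be a subsequential limit of $\mathcal L_N$ on that set. Monotonicity gives property 1, and the Poisson clocks give property 2. Lemma 3 and Theorem 1 give property 3 for finitely supported $f$, and monotone limits extend it.

It remains to check continuity. The two sides of the metric composition law are ordered by property 1. They have the same law by properties 2 and 3, so they are equal. Property 3 also determines the marginals in the reverse time direction, because both are given by the probabilities
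$$\mathbb P\big(f(x)+\mathcal M(x,s;y,t)+g(y)\le0\text{ for all }x,y\big).$$
Hence, with either endpoint fixed, the two-point laws of $\mathcal M$ are those of $\mathcal L^{-u/2}$. The spatial and temporal increment bounds of [DZ] and Kolmogorov's criterion give a continuous extension. This extension retains properties 1–3, so it is $\mathcal L^{-u/2}$. ∎
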